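# The Seiberg–Witten Equations, Double Covers, and Normal Euler Numbers of Non-orientable Surfaces

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

A closed surface $\Sigma$ in an oriented 4-manifold $X$ has a normal Euler number $e\in\mathbb Z$, whether it is orientable or not. Put $h:=\dim H_1(\Sigma,\mathbb Z_2)$. Whitney [Wh] conjectured, and Massey [Ma] proved, that a connected surface in $S^4$ satisfies $|e|\le 2h$.

For orientable surfaces in a symplectic manifold with $b_+>1$, the adjunction inequality [KM1], [OS] bounds $e$ from above in terms of the genus alone. We consider the corresponding problem for non-orientable surfaces which, like those in $S^4$, are null-homologous mod 2.

For such surfaces the signature theorem for the double branched cover gives
$$e\le 2h+4b_+(X) \tag{1}$$
(see [R], [Y], and the recent work of Chow and Freedman [CF]). Gauge theory and Floer homology have given further restrictions on non-orientable surfaces in definite manifolds and homology cobordisms [L], [LRS]. To our knowledge, (1) has remained the best general bound in symplectic manifolds. Topological methods cannot improve it, since equality occurs in every connected sum of copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$.

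We show that the dependence on $b_+$ disappears in the presence of an odd Seiberg–Witten invariant.

**Theorem 0.1** *Let $X$ be a closed, connected, oriented smooth 4-manifold with $H_1(X,\mathbb Z_2)=0$ and $b_+(X)>1$. Suppose that some $\mathrm{Spin}^c$-structure of expected dimension $0$ has odd Seiberg–Witten invariant. Then every smoothly embedded closed connected surface with $[\Sigma]=0\in H_2(X,\mathbb Z_2)$ satisfies*
$$e\le 2h+4 .$$
*If $b_+(X)\equiv 3\pmod 4$, then $e\le 2h$.*

The second inequality is sharp for every $h$, and it applies for instance to the K3 surface. We do not decide whether $e=2h+4$ can occur when $b_+\equiv1\pmod 4$ and $b_+>1$, and we obtain no bound for a single surface in a non-zero class.

For orientable $\Sigma$ one can count the fixed points of the covering involution on a monopole moduli space of the branched cover. This idea goes back to Ruan and Wang [RW] and to Fang [F]. For non-orientable $\Sigma$ the involution has no complex linear lift to any $\mathrm{Spin}^c$-structure. We therefore double the equations only over the exterior $C$ of $\Sigma$:
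$$
\left\{\begin{array}{lll}
D_A\Phi+\mathbf 1_C\,a'\cdot\Phi'=0, & F_A^+=\mu(\Phi,\Phi)+\mathbf 1_C\,\mu(\Phi',\Phi')+\omega &\text{on } X,\\[2pt]
D_A\Phi'+a'\cdot\Phi=0, & d^+a'=2\mu(\Phi,\Phi') &\text{on } C .
\end{array}\right. \tag{SW$'$}
$$
Here $(A,\Phi)$ is an ordinary configuration, $\mu$ is the polarized quadratic term of the monopole equations, and $\omega$ is a perturbation. The 1-form $a'$ and the spinor $\Phi'$ are twisted by the real line bundle of the covering.

The main point is to find a boundary condition for $\Phi'$ which is strong enough to give compactness, and weak enough to leave a large index. The coefficient of $h$ in the theorem depends on this balance. We exploit the fact that a crosscap induces a form with alternating signs on the jets of holomorphic spinors, so that only every second jet has to be killed.

As applications we obtain locally flat surfaces whose invariants are not those of any smooth one, a restriction on disjoint families of surfaces, and a genus bound for alternating knots in symplectic 4-manifolds.

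## 1. Double covers and circle bundles over non-orientable surfaces

Let $X$ be closed, connected and oriented with $H_1(X,\mathbb Z_2)=0$, and let $\Sigma\subset X$ be a connected surface which is null-homologous mod 2. We put
$$j:=\tfrac14(e-2h).$$

**Lemma 1.1** *The double cover $\tilde X$ of $X$ branched along $\Sigma$ has $b_1(\tilde X)=0$ and $b_+(\tilde X)=2b_+(X)-j$. In particular $j$ is an integer, and $j\le b_+(X)$.*

**Proof:** (cf. [Ma], [R]) With coefficients in $\mathbb Z_2$ we have $H_1(X,\Sigma)=0$, so the Smith sequence gives an exact sequence $H_2(X,\Sigma)\to H_1(\Sigma)\to H_1(\tilde X)\to0$. The first map is the boundary map of the pair, and it is onto. Thus $b_1(\tilde X)=0$, and the Euler characteristic gives $b_2(\tilde X)=2b_2(X)+h$. The $G$-signature theorem gives $\sigma(\tilde X)=2\sigma(X)-\frac e2$. ∎

Connected sum with a local projective plane of normal Euler number $2$ does not change $j$. In Sections 1–4 we may therefore assume that
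$$\Sigma=F\,\#\,\mathbb{RP}^2,\qquad F \text{ orientable of even genus } g\ge2,\qquad h=2g+1 .$$

Let $N$ be a tubular neighbourhood of $\Sigma$, let $C$ be its exterior, and put $Q:=\partial C$. Denote by $\tilde C$, $\tilde Q$ the double covers, and by $\ell$ the associated flat real line bundle. Since $\ell$ has holonomy $-1$ along the fibres of $Q\to\Sigma$, we have $H^*(Q,\ell)=0$. Hence $H^*(C,\ell)$ is the anti-invariant part of $H^*(\tilde X,\mathbb R)$, and
$$H^0(C,\ell)=H^1(C,\ell)=0,\qquad b_+(C,\ell)=b_+(X)-j. \tag{2}$$
Since $\Sigma$ is non-orientable, $H^2(N,\mathbb R)=0$ and $H^1(Q,\mathbb Z)=H^1(\Sigma,\mathbb Z)=H^1(F,\mathbb Z)$.

Choose a metric on $\Sigma$ and an orthogonal connection in the normal bundle. Give the fibre disc a rotationally symmetric metric of non-negative curvature which is a cylinder of circumference $2\pi$ near the boundary. These data define a metric on $N$ with totally geodesic fibres, and it is a product near $Q$.

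On $N$ and $Q$ we form Dirac operators with the direct sum of the pulled back Levi-Civita connection of $\Sigma$ and the natural connection in the vertical tangent bundle, as in [MOY], [Ni]. They are formally self-adjoint, and differ from the Riemannian ones by fixed terms of order zero. We extend the metric and this term over $X$. Near $Q$ the Dirac operator $D$ is then identified with $\partial_t+B$, where $t$ increases towards $N$.

The operators split into vertical and horizontal parts, $D=D_v+D_h$ on $N$ and $B=B_v+B_h$ on $Q$. Horizontal transport acts on the fibres by isometries. Therefore the anticommutator of the two parts is Clifford multiplication by the mixed component of $F_A$. Here $F_A$ denotes half the curvature of the determinant connection, and we call $A$ flat if $F_A=0$.

**Lemma 1.2** *Every solution of the 3-dimensional Seiberg–Witten equations on $Q$ or on $\tilde Q$ has vanishing spinor and flat connection.*

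**Proof:** We use the decoupling argument for Kähler surfaces ([W], [OT, Lemma 3.1]), in the version for circle bundles given in [MOY]. Pull the solution back to the circle bundle over the orientation cover of $\Sigma$. The unit vertical vector splits the spinor as $\psi=(\alpha,\beta)$. By the curvature equation, the mixed curvature acts as the off-diagonal part of $(\psi\psi^*)_0$. Hence
$$0=\|B\psi\|^2=\|B_v\psi\|^2+\|B_h\psi\|^2+2\int|\alpha|^2|\beta|^2 .$$
Thus $\alpha$ and $\beta$ lie separately in $\ker B$, and $|\alpha||\beta|=0$. By unique continuation one of them is zero. The deck transformation exchanges them, so both are zero. ∎

Fix a $\mathrm{Spin}^c$-structure on $X$, with spinor bundles $S^\pm$ and complex Dirac index $k$, and put $S:=S^+|_Q$. The structure admits flat connections over $N$. Up to gauge, every flat connection $\theta$ over $Q$ is the restriction of one of them. The gauge classes form a torus $\mathbb T\simeq H^1(F,\mathbb R)/H^1(F,\mathbb Z)$.

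A frame which is parallel along a fibre of $Q$ makes one full turn with respect to a frame of $N$ over the fibre disc. So the holonomy of $\theta$ along the fibres is $-1$ in $S$ and $+1$ in $S\otimes\ell$. Since $B_\theta^2=B_v^2+B_h^2$, the operator $B_\theta$ is invertible on $S$. On $S\otimes\ell$ it is invertible on the orthogonal complement of the fibrewise parallel sections.

The fibrewise parallel sections are the sections of a Clifford module $S_\Sigma$ over $\Sigma$, which is locally isomorphic, with its connection, to the spinor bundle. On them $B_\theta$ acts as the Dirac operator $\mathsf D_\theta$ of $S_\Sigma$.

**Lemma 1.3** *Suppose that $\mathsf D_\theta$ is invertible. The Dirac operator of $S^+\otimes\ell$ on $C$, with boundary values in the positive spectral subspace of $B_\theta$, has index*
$$k+\frac e8+\frac12\eta(\mathsf D_\theta).$$

**Proof:** Attach a cylindrical end to $N$. The fibre Dirac operator has no $L^2$-kernel, by the Lichnerowicz formula, and its essential spectrum misses $(-\frac12,\frac12)$. Hence $D^2=D_v^2+D_h^2$ is strictly positive. It follows that the untwisted boundary problem on $C$ has index $k$.

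The twisted problem has the same local index density. By [APS] its index is $k+\frac12(\eta'-\eta)$, where $\eta'$ and $\eta$ are the eta invariants of $B_\theta$ on $S\otimes\ell$ and on $S$.

We compute these as in [Ni]. Let $n>0$. On the space $\{B_v^2=n^2\}$ the operator $B_vB_h$ anticommutes with $B_\theta$, so only $\ker B_h$ contributes to the eta function. The contribution is $i_n n^{-s}$, where $i_n$ is the index of the elliptic operator $B_h:\{B_v=n\}\to\{B_v=-n\}$ on $\Sigma$.

On the orientation cover, the normal bundle becomes a complex line bundle $\nu$ of degree $2e$, with fibre coordinate $z=\exp(-t+i\varphi)$. In the component $\alpha$, the equation $\partial_t+B_v=0$ is the Cauchy–Riemann equation in $z$. So the eigenvalue $n$ belongs to the mode $z^n$, and there $B_h$ is the $\bar\partial$-operator of $K^{1/2}\otimes\nu^{-n}$, up to a flat twist. In the component $\beta$, the eigenvalue $n$ belongs to $\bar z^n$, and $B_h$ is the adjoint of the $\bar\partial$-operator of $K^{1/2}\otimes\nu^{n}$. Both operators have index $-2en$. Dividing their sum by the degree of the cover gives $i_n=-2en$.

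The number $n$ is an integer in the twisted case and lies in $\frac12+\mathbb Z$ in the untwisted case. Hence
$$\eta'=\eta(\mathsf D_\theta)-2e\,\zeta(-1)=\eta(\mathsf D_\theta)+\frac e6,\qquad \eta=-2e\,\zeta(-1,\tfrac12)=-\frac e{12}.$$
∎

## 2. A positive boundary condition for the twisted Dirac operator

The operator $\mathsf D_\theta$ can have a kernel, so its positive spectral subspace need not be continuous in $\theta$. We shall replace it by a smooth family of subspaces on which the form
$$q_\theta(s):=\langle\mathsf D_\theta s,s\rangle_{L^2}$$
is positive definite. Such families are variants of the spectral sections of Melrose and Piazza [MP]. What matters here is their exact size.

We first specify the metric on $\Sigma$. Fix a complex structure on $F$ and a point $p\in F$. Give $F^\circ:=F\setminus\{p\}$ a conformal metric with cylindrical end $[-2,\infty)\times\mathbb R/2\pi\mathbb Z$, with coordinates $(r,y)$. We obtain $\Sigma$ by cutting at $r=L$ and identifying $(L,y)$ with $(L,y+\pi)$. Put $\lambda:=\exp(-L)$. Constants in the estimates involving $\lambda$ are independent of $L\gg0$ and of $\theta$.

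Over $\{r<L\}$ we have $S_\Sigma=(K_F^{1/2}\oplus K_F^{-1/2})\otimes\Lambda$, with a flat unitary line bundle $\Lambda$. The circles $r=\mathrm{const}$ are null-homologous in $F^\circ$, so $\Lambda$ extends to $F$. As $\theta$ runs through $\mathbb T$, $\Lambda$ runs through all flat line bundles on $F$. We work in gauges in which $\theta$ varies only over $\{r<-2\}$.

We obtain in this way a Dirac operator $\mathsf D$ on $F^\circ$ too. On the end it has the form $J(\partial_r+H)$, where $J$ is Clifford multiplication by $dr$. The positive eigenvalues of $H$ are $n+\frac12$, $n\ge0$, and each occurs once in each of the two components.

Let $s=(\alpha,\beta)\in L^2_1(F^\circ)$ be smooth, with $\mathsf Ds$ supported in $\{r<0\}$. For $r\ge0$ we have $s=\exp(-rH)u$, with $u$ in the positive spectral subspace of $H$. Let $\alpha_n,\beta_n$ be the coefficients of $u$ in an orthonormal basis of Fourier modes. Up to normalization, the $\alpha_n$ are the Taylor coefficients at $p$ of $\alpha$, regarded as a section of $K_F^{1/2}\otimes\Lambda$.

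**Lemma 2.1** *There is a sign $\varepsilon$ and a linear map $s\mapsto\hat s$ to smooth spinors on $\Sigma$, such that $\mathsf D\hat s=\mathsf Ds+\xi$ with $\xi$ supported in $\{0\le r\le1\}$, and*
$$q_\theta(\hat s)=\langle\mathsf Ds,s\rangle+\varepsilon\sum_n(-1)^n\lambda^{2n+1}|\alpha_n|^2+\sum_n\pm\lambda^{2n+1}|\beta_n|^2,$$
$$\|\xi\|^2\le \mathrm{const}\cdot\lambda\sum_n\lambda^{2n+1}\left(|\alpha_n|^2+|\beta_n|^2\right).$$

**Proof:** Spinors on the Möbius band $\{r\ge0\}$ are spinors on the cylinder $\{0\le r\le 2L\}$ which are invariant under a lift of $(r,y)\mapsto(2L-r,y+\pi)$. This lift is parallel. It anticommutes with Clifford multiplication by $dr$ and commutes with Clifford multiplication by $dy$. So the invariance condition reads $s(r)=Rs(2L-r)$, where
$$(Ru)(y)=c\;dy\cdot u(y+\pi),\qquad |c|=1 .$$
The operator $R$ is a unitary involution which anticommutes with $J$ and $H$. Hence $JR$ is a self-adjoint unitary operator. It is diagonal in the Fourier basis, and because of the shift by $\pi$ its eigenvalue on the mode of $\alpha_n$ is $\varepsilon(-1)^n$.

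Put $w(r):=R\exp((r-2L)H)u$ and $\hat s:=s+\chi w$, where $\chi(r)$ vanishes for $r\le0$ and equals $1$ for $r\ge1$. Then $\hat s$ is a smooth spinor on $\Sigma$, and $\xi=\chi'Jw$ satisfies the stated estimate. On every circle we have $\langle Jw,w\rangle=0$ and $\langle Jw,s\rangle=\langle JR\exp(-2LH)u,u\rangle$. Integrating against $\chi'$ gives the formula for $q_\theta(\hat s)$. ∎

Let $\theta_0\in\mathbb T$ correspond to a fixed $\Lambda$ with $H^0(F,K_F^{1/2}\otimes\Lambda)=0$.

**Lemma 2.2** *For large $L$ there is a smooth family of orthogonal projections in $L^2(\Sigma,S_\Sigma)$, parametrized by $\mathbb T$, which differ from the positive spectral projections of $\mathsf D_\theta$ by smoothing operators. Their ranges $V_\theta\subset L^2_{1/2}$ have the following properties:*

*i) The form $q_\theta$ is positive definite and coercive on $V_\theta$.*

*ii) $\mathsf D_{\theta_0}$ is invertible, and the projection of $V_{\theta_0}$ to its positive spectral subspace has index $-\frac g2$.*

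**Proof:** We first reduce to finite dimensions on $F^\circ$. The operator $\mathsf D^+=\sqrt2\,\bar\partial$, acting on the component $\alpha$, is Fredholm of index $0$. Choose a subbundle $Y_-$ over $\mathbb T$ of some finite rank $m$, consisting of smooth $\beta$-spinors supported in $\{r<-2\}$, such that
$$\mathsf D^+:\exp(-gr)L^2_1\longrightarrow\exp(-gr)L^2/Y_-$$
is onto for all $\theta$. This is possible by unique continuation for the cokernels and compactness of $\mathbb T$. Then $Z_+:=\{\alpha\in L^2_1\mid\mathsf D\alpha\in Y_-\}$ is a bundle of rank $m$, and the jet map $(\alpha_0,\dots,\alpha_{g-1}):Z_+\to\mathbb C^g$ is onto.

A non-zero holomorphic section of a line bundle of degree $g-1$ cannot vanish to order $g$. Therefore
$$\|\alpha\|^2\le\mathrm{const}\Big(\|\mathsf D\alpha\|^2+\sum_{n<g}|\alpha_n|^2\Big)\qquad\text{for }\alpha\in Z_+. \tag{3}$$

Let $\chi_0\ge0$ be a smooth function which is positive exactly on $\{r<-1\}$, and put $Y_+:=\chi_0Z_+$ and $Y:=Y_+\oplus Y_-$. We have $Z_+\cap Y_+^\perp=0$. So the compression of $\mathsf D^+$ to a map $Y_+^\perp\to Y_-^\perp$ is injective of index $0$, and the compression $\mathsf D'$ of $\mathsf D$ to $Y^\perp$ is invertible. In particular $Z_-:=\{\beta\mid\mathsf D\beta\in Y_+\}$ projects isomorphically onto $Y_-$.

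For $\alpha\in Z_+$ let $\beta\in Z_-$ be the element whose projection is $\mathsf D\alpha$, and put $s(\alpha):=(\alpha,\beta)$. Then
$$\langle\mathsf Ds(\alpha),s(\alpha)\rangle=2\|\mathsf D\alpha\|^2,\qquad \sum_n|\beta_n|^2\le\mathrm{const}\,\|\mathsf D\alpha\|^2. \tag{4}$$

Now regard $Y$ as a space of spinors on $\Sigma$. On the flat Möbius band we have $\mathsf D^2\ge\frac14$. A partition of unity with derivatives $O(1/L)$ shows that the compression $\mathsf D'$ is invertible on $\Sigma$ too, with uniformly bounded inverse. The same argument applies to $\mathsf D_{\theta_0}$ itself.

We obtain a $q_\theta$-orthogonal splitting
$$L^2_{1/2}(\Sigma,S_\Sigma)=Y^\perp\oplus Z,\qquad Z:=\{s\mid\mathsf Ds\in Y\},\qquad\dim Z=2m .$$
Let $\pi$ be the projection to $Z$. For $s\in Z_+\oplus Z_-$ we have $\pi\hat s=\hat s-\mathsf D'^{-1}\xi$, hence
$$q_\theta(\pi\hat s)=q_\theta(\hat s)-\langle\xi,\mathsf D'^{-1}\xi\rangle. \tag{5}$$

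Let $Z_0\subset Z_+$ be defined by the conditions $\alpha_n=0$ for all $n<g$ with $\varepsilon(-1)^n=-1$. Since $g$ is even, this is a subbundle of rank $m-\frac g2$. For $\alpha\in Z_0$ and $s=s(\alpha)$, Lemma 2.1 and (3)–(5) give
$$
\begin{aligned}
q_\theta(\pi\hat s)&\ge(2-c_1\lambda)\|\mathsf D\alpha\|^2+(1-c_1\lambda)\sum_{n<g}\lambda^{2n+1}|\alpha_n|^2-c_1\lambda^{2g+1}\|\alpha\|^2\\
&\ge\left(c_2\lambda^{2g-1}-c_1\lambda^{2g+1}\right)\|\alpha\|^2
\end{aligned}
$$
with positive constants $c_1,c_2$. For small $\lambda$, these vectors $\pi\hat s$ therefore form a subbundle $W\subset Z$ of rank $m-\frac g2$ on which $q_\theta$ is positive definite.

Define $V_\theta$ as the sum of $W$ and the positive spectral subspace of $\mathsf D'$ in $Y^\perp$. The two summands are $q_\theta$-orthogonal, which proves i). The assertions about the projections hold because $\mathsf D'$ is invertible and $Y$, $W$ are finite dimensional spaces of smooth spinors.

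At $\theta_0$ the form $\langle\mathsf Ds,s\rangle$ on $Z_+\oplus Z_-$ is non-degenerate of signature $(m,m)$. By Lemma 2.1 and (5), so is $q_{\theta_0}$ on $Z$. Hence $V_{\theta_0}$ has codimension $\frac g2$ in a positive subspace $V^+$ which has a negative complement $V^-$. The projections of $V^\pm$ to the corresponding spectral subspaces are injective. Their direct sum is a compact perturbation of the identity, so both are isomorphisms. This proves ii). ∎

**Lemma 2.3** *We have $|\eta(\mathsf D_{\theta_0})|\to\frac12$ as $L\to\infty$.*

**Proof:** Replace $F$ by $S^2$, keeping the Möbius band and its Clifford module. This gives a Dirac operator on $\mathbb{RP}^2$, which is invertible for every metric. Its eta invariant is independent of the metric [Gi]. For the round metric the eigenvalues are $(-1)^n(n+1)$, up to a common sign, with multiplicities $2(n+1)$. So this eta invariant is $\pm\frac12$.

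Compare the integrals $\pi^{-1/2}\int_0^\infty x^{-1/2}\,\mathrm{Tr}(\mathsf D\exp(-x\mathsf D^2))\,dx$ for the two surfaces. Both have area $O(L)$ and a uniform spectral gap, so the range $x\ge L$ contributes $o(1)$.

For $x\le L$, finite propagation speed shows that the pointwise trace is determined by the ball of radius $L/2$, up to an error whose total contribution is $o(1)$. At points with $r\le L/2$ we may compute on an oriented surface, where the pointwise trace vanishes by chirality. At the other points the balls in the two surfaces agree. ∎

We now fix a large $L$.

**Proposition 2.4** *There is a smooth, gauge equivariant family of pseudo-differential projections $P_\theta$ in $S\otimes\ell$ over $Q$, with the principal symbol of the positive spectral projection of $B_\theta$, such that:*

*i) There is $c>0$ with $\langle B_\theta\psi,\psi\rangle\ge c\|\psi\|_{L^3}^2$ for all $\theta$ and all $\psi\in L^2_{1/2}$ in the range of $P_\theta$.*

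*ii) The Dirac operator of $S^+\otimes\ell$ on $C$, with boundary values in the range of $P_{\theta_0}$, has index $k+\Delta$, where $\Delta\ge\frac j2-\frac14$. In particular $\Delta\ge1$ if $j\ge1$.*

**Proof:** Take $V_\theta$ on the fibrewise parallel sections, and the positive spectral subspace on their complement. Then i) follows from Lemma 2.2, compactness of $\mathbb T$, and the embedding $L^2_{1/2}(Q)\subset L^3(Q)$. Lemmas 1.3, 2.2 and 2.3 give
$$\Delta=\frac e8+\frac12\eta(\mathsf D_{\theta_0})-\frac g2\ \ge\ \frac e8-\frac12-\frac g2=\frac j2-\frac14 .$$
∎

## 3. The partially doubled Seiberg–Witten equations

From now on $X$ and the $\mathrm{Spin}^c$-structure are as in Theorem 0.1. Since the expected dimension is $0$, we have $b_+(X)=2k-1$. Put
$$X_T:=C\cup([-T,T]\times Q)\cup N,\qquad C_T:=C\cup([-T,0]\times Q),\qquad Q_0:=\{0\}\times Q .$$
Fix a connection $A_0$ which is flat over $N$ and equal to $\theta_0$ on the neck. Choose a perturbation $\omega$ with $|\omega|\le1$, supported in a fixed ball in $C$, such that the equations on $X_T$ have no reducible solutions. This is possible because a non-zero harmonic form cannot vanish on a ball.

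We work with fields of class $L^3_1$, and we need a gauge in which the restriction to $Q_0$ is coclosed. For a coclosed imaginary 1-form $a_c$ on $X_T$, let $df$ be the exact part of its pull-back to $Q_0$, where $\int f=0$. Let $E$ be a fixed extension operator, supported in $\{|t|<\frac12\}$, which is bounded from the respective trace spaces to $L^2_2$ and to $L^3_2$. The forms
$$a=a_c-dEf$$
make up a slice $\mathcal S$ which is gauge equivalent to the Coulomb slice. For $a\in\mathcal S$ we write
$$(A_0+a)|_{Q_0}=\theta+b_1,$$
where $\theta-\theta_0$ is harmonic and $b_1$ is coexact.

Let $\mathcal S'$ be the space of coclosed imaginary 1-forms $a'$ on $C_T$, with values in $\ell$, whose pull-back $b'$ to $Q_0$ lies in the closed span of the positive eigenspaces of $*d$.

We consider the equations (SW$'$), with $X_T$, $C_T$ in place of $X$, $C$, for
$$A=A_0+a,\qquad a\in\mathcal S,\qquad a'\in\mathcal S',\qquad (1-P_\theta)\,\Phi'|_{Q_0}=0 .$$
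The equations say that $(A+a',\Phi+\Phi')$ is a monopole on $\tilde C_T$, and that $(A,\Phi)$ is a monopole on $X_T\setminus C_T$.

The parameter $\theta$ lies in an affine space, and $P_\theta-P_{\theta_0}$ has order $-1$. Parallel transport along rays gives a smooth family of invertible operators $G_\theta$, equal to $1$ up to order $-1$, with $G_\theta P_\theta=P_{\theta_0}G_\theta$. We write the boundary condition as $(1-P_{\theta_0})G_\theta\Phi'|_{Q_0}=0$.

The equations and the boundary condition now define a smooth map $\mathcal F$ between Banach spaces. It is equivariant for $G:=S^1\times\{1,\tau\}$, where $S^1$ multiplies $(\Phi,\Phi')$ and $\tau$ changes the sign of $(a',\Phi')$. Denote by $\mathbb R$, $\mathbb C$ the trivial and the standard representation of $S^1$, and by $\tilde{\mathbb R}$, $\tilde{\mathbb C}$ their twists by the sign character of $\tau$.

**Proposition 3.1** *We have $\mathcal F=\mathcal F_0+\mathcal K$, where $\mathcal K$ is a compact map with compact derivative, and $\mathcal F_0$ is a linear Fredholm operator with equivariant index*
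$$k\,\mathbb C+(k+\Delta)\,\tilde{\mathbb C}-(2k-1)\,\mathbb R-(2k-1-j)\,\tilde{\mathbb R}.$$
*The operator $d^+$ is injective on $\mathcal S$ and on $\mathcal S'$.*

**Proof:** Put
$$\mathcal F_0(a,\Phi,a',\Phi'):=\left(d^+a,\ D_{A_0}\Phi,\ d^+a',\ D_{A_0}\Phi',\ (1-P_{\theta_0})\Phi'|_{Q_0}\right).$$
The remainder is compact, since $L^3_1\subset L^6$ is compact and $G_\theta-1$ has order $-1$.

The problem for $a'$ is the anti-invariant part of Khandhawit's double Coulomb problem [Kh] on $\tilde C_T$. It is elliptic, with the same index as the spectral boundary problem. By (2) and $H^*(Q,\ell)=0$, this index is $-(2k-1-j)$. The problem for $\Phi'$ has index $k+\Delta$ by Proposition 2.4. For both problems, ellipticity gives the same Fredholm theory in $L^3$ as in $L^2$ [S], [Gr].

Injectivity on $\mathcal S$ follows from $b_1(X)=0$. On $\mathcal S'$, Stokes' theorem gives $2\|d^+a'\|^2=\|da'\|^2+\langle*db',b'\rangle$. So an element of the kernel is closed and coclosed with $b'=0$, and it vanishes since $H^1(C,Q;\ell)=0$. ∎

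Let
$$\mathcal L(b,\psi):=\tfrac12\langle*db,b\rangle+\tfrac12\langle B_{\theta_0+b}\psi,\psi\rangle$$
be the Chern–Simons–Dirac functional of $Q$, and let $\tilde{\mathcal L}$ be that of $\tilde Q$. Both are gauge invariant, since the first Chern classes are torsion. For a configuration as above, we write $\mathcal L(t)$ for the value of $(A,\Phi)$ on $\{t\}\times Q$. For $t\le0$ we write $\tilde{\mathcal L}(t)$ for the value of $(A+a',\Phi+\Phi')$ on $\{t\}\times\tilde Q$.

Denote by $\psi$, $\psi'$ the restrictions of $\Phi$, $\Phi'$ to $Q_0$. The next lemma is the reason for our boundary conditions.

**Lemma 3.2** *There is $\delta>0$, independent of $T$, such that $\tilde{\mathcal L}(0)\ge2\mathcal L(0)$ whenever the boundary conditions hold and $\|b_1\|_{L^3}+\|\psi\|_{L^3}\le\delta$.*

**Proof:** Terms which are odd under the covering involution integrate to zero over $\tilde Q$. Hence
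$$\tilde{\mathcal L}(0)-2\mathcal L(0)=\langle*db',b'\rangle+\langle B_\theta\psi',\psi'\rangle+\langle b_1\cdot\psi',\psi'\rangle+2\,\mathrm{Re}\langle b'\cdot\psi,\psi'\rangle .$$
The first two terms are bounded below by a fixed positive multiple of $\|b'\|_{L^3}^2+\|\psi'\|_{L^3}^2$. By Hölder's inequality, the last two are bounded in absolute value by $\mathrm{const}\cdot\delta$ times the same expression. ∎

We denote by $\mathcal U$ the $G$-invariant open set $\{\|b_1\|_{L^3}+\|\psi\|_{L^3}<\delta\}$. It plays the role of an isolating neighbourhood, as in Manolescu's construction [Mn].

## 4. The moduli space and its fixed points

We recall the energy estimates for monopoles [KM2, §4.5]. Put
$$\mathcal E:=\|F_A\|_{L^2}^2+\|\nabla_A\Phi\|_{L^2}^2+\|\Phi\|_{L^4}^4 .$$
Along a solution on a cylinder over $Q$ or $\tilde Q$, the functional is non-increasing. On a cylinder of length $1$,
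$$\mathcal E\le\mathrm{const}\left(\text{drop of the functional}+\|\Phi\|_{L^2}^2\right). \tag{6}$$
On the fixed pieces $\tilde C$ and $N$ one has
$$\tilde{\mathcal L}(-T)\le c_3-c_4\,\mathcal E(\tilde C),\qquad -\mathcal L(T)\le c_3-c_4\,\mathcal E(N), \tag{7}$$
with positive constants independent of $T$. Finally, the Weitzenböck formula gives $d^*d|\Phi|^2+c_5|\Phi|^4\le c_6|\Phi|^2$, which bounds $|\Phi|$ uniformly on compact subsets of the interior.

Our modification of the Dirac operator does not affect these statements. It adds interior terms bounded by $\mathrm{const}\,|\Phi|(|\Phi|+|\nabla_A\Phi|)$ and boundary terms bounded by $\mathrm{const}\,|\Phi|^2$, and these can be absorbed.

**Lemma 4.1** *Consider a sequence of monopoles on $[0,1]\times Q$ or $[0,1]\times\tilde Q$ for which the drop of the functional tends to $0$. Then $\mathcal E\to0$. Uniformly on all slices, including the boundary slices, the functional tends to $0$, and so do the $L^3$-norms of the spinor and of the coexact part of the connection.*

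**Proof:** By (6), $\mathcal E$ is bounded. After gauge transformations, every subsequence has a further subsequence which converges in the interior to a solution with zero drop. The spinor of the limit vanishes by Lemma 1.2. Together with the $L^4$-bound this gives $\|\Phi\|_{L^2}\to0$, and then $\mathcal E\to0$ by (6).

In a Coulomb–Neumann gauge, the configurations therefore approach a compact set of flat connections in $L^2_1$. The remaining assertions follow from the trace theorem. ∎

**Proposition 4.2** *For large $T$, the zero set of $\mathcal F$ in $\mathcal U$ is compact, and $S^1$ acts freely on it. Every zero of $\mathcal F$ with $(a',\Phi')=0$ lies in $\mathcal U$.*

**Proof:** Consider zeros which either satisfy $\|b_1\|_{L^3}+\|\psi\|_{L^3}\le\delta$ or have $(a',\Phi')=0$. In both cases $\tilde{\mathcal L}(0)\ge2\mathcal L(0)$. So the function which equals $\tilde{\mathcal L}(t)$ on $[-T,0]$ and $2\mathcal L(t)$ on $(0,T]$ is non-increasing. By (7), its total drop is bounded independently of $T$.

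Hence each of $[-T,-1]$ and $[1,T]$ contains a unit interval on which the drop is $O(1/T)$. By Lemma 4.1 the function is $o(1)$ on these intervals, and by monotonicity it is $o(1)$ between them. Applying Lemma 4.1 again, to $[-1,0]\times\tilde Q$ and $[0,1]\times Q$, we get
$$\|b_1\|_{L^3}+\|\psi\|_{L^3}+\|(\Phi,\Phi')\|_{L^4(|t|\le1)}\le\epsilon(T),\qquad\epsilon(T)\to0. \tag{8}$$
Here $\Phi'$ is extended by zero. For large $T$ this proves the last assertion, and it shows that the zero set in $\mathcal U$ is closed.

We claim that this set is bounded in $L^3_1$. The energy bounds, and the injectivity of $d^+$ in Proposition 3.1, bound all the fields in $L^2_1$ by constants depending on $T$. In particular $\theta$ is bounded. The spinors are bounded pointwise outside $\{|t|<\frac12\}$.

Let $\chi(t)$ be a cut-off function supported in $\{|t|<1\}$ and equal to $1$ on $\{|t|\le\frac12\}$. Every quadratic term in the equations contains a spinor. So the elliptic estimates on the collar, the multiplication $L^4\times L^{12}\to L^3$, and (8) give
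$$\|\chi(a_c,a',\Phi,\Phi')\|_{L^3_1}\le c_7\,\epsilon(T)\,\|\chi(a,a',\Phi,\Phi')\|_{L^{12}}+c(T),$$
where $c_7$ does not depend on $T$. The boundary term $(P_\theta-P_{\theta_0})\psi'$ is of lower order and has been included in $c(T)$.

We have $L^3_1\subset L^{12}$ and $\|\chi a\|_{L^3_1}\le\mathrm{const}\,\|\chi a_c\|_{L^3_1}$, again with constants independent of $T$. For large $T$ the first term on the right can therefore be absorbed. Now the spinors are bounded in $L^{12}$ everywhere, and the equations bound first the forms and then the spinors in $L^3_1$. Compactness follows from Proposition 3.1.

A zero with non-trivial stabilizer in $S^1$ has $\Phi=0$ and $\Phi'=0$, hence $F_A^+=\omega$ on $X_T$. This was excluded by the choice of $\omega$. ∎

We can now prove the main result.

**Theorem 4.3** *Under the assumptions of Theorem 0.1 we have $j\le1$. If $j=1$, then $k$ is odd, that is, $b_+(X)\equiv1\pmod4$.*

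**Proof:** Suppose $j\ge1$, so that $\Delta\ge1$. Choose a finite dimensional $G$-subspace $\mathcal W$ of the target to which $\mathcal F$ is transverse near its zero set in $\mathcal U$. Let $\mathcal P$ be a small invariant neighbourhood of this zero set in $\mathcal F^{-1}(\mathcal W)$. Then $M:=\mathcal P/S^1$ is a finite dimensional manifold with an involution $\tau$. The map $\mathcal F$ induces an equivariant section of the bundle $\mathcal P\times_{S^1}\mathcal W$, with compact zero set.

Since $S^1$ acts freely, the fixed set of $\tau$ in $M$ is the disjoint union of
$$M_1:=\{a'=0,\ \Phi'=0\}\qquad\text{and}\qquad M_2:=\{a'=0,\ \Phi=0\}.$$
Over $M_i$ the section takes values in the invariant part of the bundle. By Proposition 3.1, the expected dimensions of the zero sets in $M_1$, $M_2$ and $M$ are
$$0,\qquad 2\Delta,\qquad 2\Delta+j+1 .$$

By Proposition 4.2, the zero set in $M_1$ is the whole Seiberg–Witten moduli space of $X_T$. Scaling the additional term of the Dirac operator to zero preserves compactness and creates no reducibles. So the mod 2 count $n_1$ of zeros in $M_1$ is the Seiberg–Witten invariant, and it is odd.

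Now add $u\,\tilde{\mathbb C}\oplus v\,\tilde{\mathbb R}$ to the fibre $\mathcal W$, keeping $M$ and extending the section by zero. The problem on $M_1$ is unchanged. The other two expected dimensions become
$$2(\Delta-u)\qquad\text{and}\qquad 2(\Delta-u)+j+1-v .$$
Suppose that the first of these is at most $0$ and the second equals $1$. We perturb the section equivariantly, with compact support, in three steps. First we make it transverse on $M_1$ and $M_2$. Next we make its normal derivative surjective at each of the finitely many fixed zeros, which is possible because the normal index is $1$. Finally we make it transverse where $\tau$ acts freely.

The zero set is then a closed 1-manifold with an involution whose fixed points are isolated. Their number is even. Hence the number $n_2$ of zeros in $M_2$ satisfies
$$n_2\equiv n_1\equiv1\pmod2. \tag{9}$$

If $j\ge2$, take $u=\Delta+1$ and $v=j-2$. The expected dimension in $M_2$ is then negative, so $n_2=0$. This contradicts (9).

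If $j=1$, take $u=\Delta$ and $v=1$. We compute $n_2$ by a simple case of the divisibility argument of Bauer and Furuta [BF]. With only $\Delta-1$ added copies of $\tilde{\mathbb C}$, a generic zero set in $M_2$ is a closed surface $M'$. The last copy gives $n_2\equiv\langle w_2(\mathcal H),[M']\rangle$, where $\mathcal H$ is the complex line bundle associated with $\mathcal P$.

The derivative of $\mathcal F$ is equivariantly homotopic to $\mathcal F_0$ through Fredholm operators. So, up to trivial summands, $TM'$ is stably isomorphic to
$$(k+\Delta)\mathcal H-(\Delta-1)\mathcal H=(k+1)\mathcal H .$$
Thus $M'$ is orientable, and
$$0=\langle w_2(M'),[M']\rangle\equiv(k+1)\,n_2\pmod 2 .$$
By (9), $k$ is odd. ∎

Since $e=2h+4j$, this proves Theorem 0.1.

## 5. Applications

In this section surfaces are closed and connected, unless a boundary is mentioned.

**Corollary 5.1** *Let $X$ be a closed symplectic 4-manifold with $H_1(X,\mathbb Z_2)=0$.*

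*i) Every smooth surface which is null-homologous mod 2 satisfies $e\le2h+4$. In $\mathbb{CP}^2$ equality occurs for every $h$.*

*ii) Suppose $b_+(X)\equiv3\pmod4$, and let $h\ge1$ and $e\ge-2h$. A smooth non-orientable surface with invariants $(h,e)$ which is null-homologous mod 2 exists in $X$ if and only if one exists in $S^4$.*

**Proof:** For $b_+=1$ the inequality is (1). For $b_+>1$ the canonical $\mathrm{Spin}^c$-structure has invariant $\pm1$ [T], so Theorem 0.1 applies. A conic in $\mathbb{CP}^2$ has $(h,e)=(0,4)$, and we can add local projective planes with $e=2$.

In ii), Theorem 0.1 and Lemma 1.1 give $e\le2h$ and $e\equiv2h\pmod4$. All such pairs with $e\ge-2h$ are realized in a ball, by sums of projective planes with $e=\pm2$. ∎

**Remark 5.2** *Let $X$ be as in Theorem 0.1, simply connected and not spin. For every $h$ it contains a locally flat surface, null-homologous mod 2, with $e=2h+4b_+(X)$. The K3 surface contains such surfaces with $e=2h+4$ for every $h\ge2$. No smooth surface which is null-homologous mod 2 has these invariants.*

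**Proof:** By the theorems of Donaldson and Freedman [D], [Fr], $X$ is homeomorphic to a connected sum of copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$. Take the sum of one conic from each $\mathbb{CP}^2$, and add local projective planes with $e=2$. The K3 surface has a topological summand $S^2\times S^2$, in which a smooth curve of bidegree $(2,2)$ has $(h,e)=(2,8)$. The last assertion is Theorem 0.1. ∎

Chow and Freedman [CF] bound the number of disjoint locally flat projective planes with $|e|>2$ in a closed 4-manifold. In the smooth category we get the following statement for positive $e$.

**Corollary 5.3** *Let $X$ be as in Theorem 0.1, with $b_+(X)\equiv3\pmod4$. Pairwise disjoint smooth surfaces $\Sigma_i$ with $e_i>2h_i$ have linearly independent classes in $H_2(X,\mathbb Z_2)$.*

**Proof:** If the classes of a non-empty subfamily add up to zero, join its members by tubes. Both $e$ and $h$ are additive, so the resulting surface contradicts Theorem 0.1. ∎

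The theorem also has consequences for orientable surfaces with boundary. We normalize the signature of knots so that the right-handed trefoil has $\sigma=-2$.

**Corollary 5.4** *Let $X$ be as in Theorem 0.1, and let $X^\circ$ be the complement of an open ball. Suppose that an alternating knot $K\subset\partial X^\circ$ bounds a smooth, oriented, null-homologous surface of genus $\gamma$ in $X^\circ$. Then*
$$\gamma\ge-\tfrac12\sigma(K)-1 .$$
*If $b_+(X)\equiv3\pmod4$, then $\gamma\ge-\frac12\sigma(K)$.*

**Proof:** The two checkerboard surfaces of a reduced alternating diagram have definite Goeritz forms of opposite signs. These are the intersection forms of the double covers of the ball, branched along the pushed-in surfaces [GL]. Close up the given surface by the checkerboard surface whose cover is negative definite, and let $b$ be its first Betti number.

The resulting surface $\Sigma$ is null-homologous mod 2, and $h=2\gamma+b$. The branched cover of $X^\circ$ has signature $2\sigma(X)+\sigma(K)$ [V]. Hence
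$$2\sigma(X)-\frac e2=\sigma(\tilde X)=2\sigma(X)+\sigma(K)-b,$$
and $j=-\frac12\sigma(K)-\gamma$. Now apply Theorem 0.1. ∎

The topological bound in this situation is $\gamma\ge-\frac12\sigma(K)-b_+(X)$. A special case of Corollary 5.4 is that the right-handed trefoil bounds no null-homologous disc in $K3\,\#\,\overline{\mathbb{CP}}{}^2$. This was proved by Manolescu, Marengon and Piccirillo [MMP] with a different method.
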